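\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{prop}[defn]{Proposition}
\theoremstyle{remark}
\newtheorem*{remstar}{Remark}
\newtheorem*{exstar}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}

\begin{document}

\title[Mean density and the $\Sine$ process]{Constant mean density implies $\Sine$ universality, and the spectral measures of general $\beta$-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\beta>0$, we prove that a sequence of $\beta$-ensembles converges to the $\Sine$ process if and only if its mean density converges vaguely to Lebesgue measure. Nothing is assumed about the weights: they may be singular and may depend arbitrarily on the number of particles. Under the same condition the characteristic polynomials, deterministically normalized, converge to the stochastic zeta function. We also show that, for every limit of $\beta$-ensembles on the Pickrell set, the Gaussian parameter $\gamma_2$ is non-random and $\gamma_1$ is a compensated principal value. Among these limits, the spectral measure of the Hua-Pickrell measure $m^{(0)}$ is therefore characterized, up to two constants, by its first correlation function.
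\end{abstract}

\maketitle

\section{Introduction: main objects and results}

\subsection{Main objects}
Borodin and Olshanski \cite{BO} found the sine process in the ergodic decomposition of a natural measure on infinite Hermitian matrices, and Qiu \cite{Q} completed the description of that decomposition. Both works rely on an explicit weight and on determinantal formulas. We ask what forces the answer when neither is available. It turns out that the parameters $\gamma_1,\gamma_2$ are controlled by the logarithmic repulsion alone, and that the sine process is then singled out by its mean density.

\subsubsection{$\beta$-ensembles}
Fix $\beta>0$. The \emph{$\beta$-ensemble} with $N$ particles and \emph{weight} $\mu$, a Radon measure on $\R$, is the random configuration $Y=\{y_1,\dots,y_N\}$ with law
\[
\frac1Z\prod_{i<j}|y_i-y_j|^\beta\prod_{i=1}^N\mu(dy_i).
\]
We only require $0<Z<\infty$. We write $Y(J)$ for the number of points in $J$, and $Y(f)=\sum_{y\in Y}f(y)$. The \emph{intensity}, or mean density, is the measure $\rho(J)=\E Y(J)$. Configurations carry the vague topology.

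The class of $\beta$-ensembles is stable under real M\"obius maps whose pole is not an atom of $\mu$. In particular, any rescaling can be absorbed in the weight, and the Cayley transform brings ensembles on the circle into the class.

\subsubsection{The $\Sine$ process}
Let $\theta_1,\dots,\theta_N\in(-\pi,\pi)$ form the circular $\beta$-ensemble. The points
\begin{equation}\label{cayley}
y_j=\frac N\pi\tan\frac{\theta_j}2
\end{equation}
form a $\beta$-ensemble with intensity $(1+\pi^2y^2/N^2)^{-1}dy$. As $N\to\infty$ they converge in law to the process $\Sine$, normalized here to have intensity one \cite{KS,VV,Na}. The \emph{stochastic zeta function} \cite{CNN,VV2} is
\[
\zeta_\beta(z)=\lim_{R\to\infty}\prod_{y\in\Sine,\ |y|\le R}(1-z/y).
\]

\subsubsection{The Pickrell set}
Let $\Omega$ be the set of $\omega=((x_\ell)_{\ell\in\mathbb Z\setminus\{0\}},\gamma_1,\delta)$ with
\[
x_1\ge x_2\ge\dots\ge0\ge\dots\ge x_{-2}\ge x_{-1},\quad \gamma_1\in\R,\quad \gamma_2:=\delta-\sum_\ell x_\ell^2\ge0,
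\]
in the topology of coordinatewise convergence. A finite configuration $X\subset\R$ defines a point $\omega(X)\in\Omega$: its positive and negative points, completed by zeros, give the $x_\ell$, while $\gamma_1=\sum_{x\in X}x$ and $\delta=\sum_{x\in X}x^2$.

The points of $\Omega$ index the ergodic $U(\infty)$-invariant probability measures $\eta_\omega$ on infinite Hermitian matrices \cite{OV}; see \cite{AN,A22} for general $\beta$. For $\Re s>-1/2$ the Hua-Pickrell measure is $m^{(s)}=\int\eta_\omega\,\M^{(s)}(d\omega)$. Its spectral measure $\M^{(s)}$ is the weak limit of the laws of $\omega(X_N)$, where $X_N$, the spectrum of the $N\times N$ corner divided by $N$, is a $2$-ensemble \cite{BO}. Under $\M^{(0)}$ the points $-1/(\pi x_\ell)$ form the sine process. Qiu \cite{Q} proved that $\gamma_2=0$ under $\M^{(s)}$ and, for real $s$, that $\gamma_1$ is the principal value of $\sum x_\ell$. As in \cite{Q}, we let $\phi_k$ be the even function that equals $0$ on $[0,1/(2k^2)]$, equals $1$ on $[1/k^2,\infty)$, and is linear in between.

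\subsubsection{Earlier work on universality}
For general $\beta$, convergence to $\Sine$ has been proved for sufficiently smooth potentials under conditions on the equilibrium measure \cite{BEY,Sh,BFG}. For $\beta=2$, orthogonal polynomials allow far weaker hypotheses \cite{ELS}. The result closest to ours is due to Lubinsky \cite{Lu}: for $\beta=2$ and a fixed measure with a positive continuous density near the point considered, universality is equivalent to universality along the diagonal of the Christoffel--Darboux kernel. Varying weights are treated in \cite{LL}.

Several intrinsic characterizations of $\Sine$ are known. It satisfies the DLR equations of the log-gas without external field \cite{DHLM} and is the unique minimizer of the free energy \cite{EHL}. Uniqueness for the DLR equations is the subject of \cite{A26}; see also \cite{CL}. It is also determined by its full hierarchy of loop equations \cite{BH,R}. Each of these descriptions presupposes that the external field is trivial at the microscopic scale. In our setting the field is unknown, and its triviality is the main thing to prove.

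\subsection{Formulation of the main results}

\subsubsection{Universality}

\begin{thm}\label{main}
Let $\beta>0$, and let $Y_n$ be $\beta$-ensembles with arbitrary weights and particle numbers. The following are equivalent:
\begin{itemize}
\item[(i)] the intensities of $Y_n$ converge vaguely to Lebesgue measure;
\item[(ii)] $Y_n$ converges in law to $\Sine$.
\end{itemize}
When they hold, all correlation measures converge vaguely. Moreover, there are deterministic functions $b_n$, holomorphic on discs that exhaust $\C$, such that
\[
e^{-b_n(z)}\prod_{y\in Y_n}(1-z/y)\longrightarrow\zeta_\beta(z)
\]
in law, for the topology of locally uniform convergence.
\end{thm}

So a failure of bulk universality can always be seen in the one-point function. Since the sequence is arbitrary, the theorem has the following uniform form. Fix a metric for convergence in law.

\begin{cor}
For every $\varepsilon>0$ there is $L=L(\beta,\varepsilon)$ such that every $\beta$-ensemble with $|\rho(J)-|J||\le1/L$ for all intervals $J\subset[-L,L]$ is within distance $\varepsilon$ of $\Sine$.
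\end{cor}

Flatness on scales much larger than the spacing is not enough. Indeed, if $\mu$ consists of $N$ atoms at consecutive integers, then $Y$ is deterministic.

\begin{exstar}
Theorem \ref{main} gives universality for log-gases with a prescribed density of states, in the spirit of Balian \cite{Ba}. Let $\sigma$ be any atomless probability measure. For $M>N$ choose $t_1<\dots<t_M$ with $\sigma(-\infty,t_j]=(j-\frac12)/M$. The mean map of an exponential family is onto the relative interior of the convex hull of its support. Hence some weight on these points makes each of them occupied with probability $N/M$. Let $N\to\infty$ and $M/N\to\infty$. Then $N\sigma'(E)(Y-E)$ converges to $\Sine$ at \emph{every} point $E$ where $\sigma$ has a finite positive derivative.
\end{exstar}

\subsubsection{Spectral measures}

\begin{thm}\label{spectral}
Let $X_n$ be $\beta$-ensembles, and suppose that $\omega(X_n)$ converges in law to a probability measure $\M$ on $\Omega$.
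\begin{itemize}
\item[(1)] The parameter $\gamma_2$ is $\M$-almost surely constant.
\item[(2)] There are constants $c_k$ such that, $\M$-almost surely,
\[
\gamma_1=\lim_{k\to\infty}\Big(c_k+\sum_\ell x_\ell\phi_k(x_\ell)\Big).
\]
\item[(3)] If the nonzero $x_\ell$ have intensity $dx/(\pi x^2)$, then the points $-1/(\pi x_\ell)$ form the $\Sine$ process, and the constants $c_k$ converge.
\end{itemize}
\end{thm}

By (1) and (2), $\omega$ is almost surely determined by its point configuration. This extends a main conclusion of \cite{Q} to all weights and all $\beta$, although the constants are not evaluated. For $\beta=2$, in the situation of (3), the measure $\int\eta_\omega\,\M(d\omega)$ is the law of $X+a\cdot1+G$. Here $X$ has law $m^{(0)}$, $a$ is a constant, and $G$ is an independent multiple of the infinite GUE matrix. We do not know whether a non-constant limiting intensity, such as that of $\M^{(s)}$ with $s\ne0$, determines the limit process for every $\beta$.

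\subsubsection{The method}
For fixed $N$, the intensity determines the ensemble by the convexity argument of Hohenberg and Kohn \cite{HK}. That argument is global and says nothing about scaling limits. We proceed in four steps.

First, the FKG inequality yields fluctuation bounds that do not depend on the weight. Second, these bounds show that any limit is a Gibbs state in some unknown, locally integrable potential $V$. Third, we apply two opposite local translations, as in the entropy proofs of the Mermin--Wagner theorem \cite{FP}, used for the planar Coulomb gas in \cite{Le}. The new point is that the translations can be chosen so that, for constant intensity, their contributions from $V$ cancel \emph{exactly}. This forces $V$ to be constant. Fourth, we identify the limit through strict convexity of the energy in the gaps, an idea taken from \cite{EHL}. We use it in the form of a Pr\'ekopa--Leindler concentration bound, as in \cite{Ma}.

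\section{Finite $\beta$-ensembles}

Constants $C,C_p$ may depend on $\beta$, but not on the weight or on the number of particles. We call a weight \emph{regular} if it has compact support and a bounded density.

\subsection{Removing one particle}

\begin{lem}\label{compare}
Let $\nu$ be atomless. Suppose that the $m$-particle ensemble $Y$ with weight $e^g\nu$ and the $(m-1)$-particle ensemble $Y^-$ with weight $\nu$ both exist. Assume either that $g=0$, or that $\nu$ is carried by an interval of length $d$ on which $g$ is $(\beta/d)$-Lipschitz. Then, for all $t$,
\[
0\le\E Y(-\infty,t]-\E Y^-(-\infty,t]\le1.
\]
\end{lem}

\begin{proof}
With respect to $\nu^{\otimes(m-1)}$, the ordered points of $Y^-$ have density proportional to $\prod_{i<j}(u_j-u_i)_+^\beta$. For $u\le u'$ and $v\le v'$ we have
\[
(v-u)_+(v'-u')_+\ge(v'-u)_+(v-u')_+,
\]
so this density is log-supermodular. By the FKG inequality \cite{KR}, two coordinatewise increasing functions of the ordered points are positively correlated.

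Given that the largest point of $Y$ is $v$, the other points have the law of $Y^-$ tilted by $\prod_ie^{g(u_i)}(v-u_i)_+^\beta$. By the hypothesis on $g$, this tilt is decreasing in each coordinate. It therefore raises the mean number of points in $(-\infty,t]$, which gives the lower bound. Given that the smallest point is $v$, the tilt is $\prod_ie^{g(u_i)}(u_i-v)_+^\beta$, which is increasing. This gives the upper bound.
\end{proof}

For a regular weight $\mu$ and $a\in\R$, let $Y^a$ be the ensemble with $N-1$ particles and weight $|y-a|^\beta\mu(dy)$. It is the reduced Palm process of $Y$ at $a$.

\begin{lem}\label{palm}
Let $\mu$ be regular. If $J$ is a bounded interval with endpoint $a$, then $0\le\E Y(J)-\E Y^a(J)\le1$. If $f$ is continuous, vanishes at $\pm\infty$ and has total variation $\tau$, then $|\E Y(f)-\E Y^a(f)|\le2\tau$.
\end{lem}

\begin{proof}
The map $u=-1/(y-a)$ sends $Y$ and $Y^a$ to ensembles with $N$ and $N-1$ particles and with the same weight, namely the image of $|y-a|^{\beta(N-1)}\mu(dy)$. It sends $J$ to a half-line. The first claim is thus Lemma \ref{compare} with $g=0$. Integration by parts in $u$ then bounds the second difference by $|f(a)|+\tau\le2\tau$.
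\end{proof}

\subsection{Fluctuations for an arbitrary weight}
For fixed $N$, truncating and mollifying $\mu$ produces regular weights whose ensembles converge weakly in $\R^N$ to the given one. The next two statements pass to such limits. In the first, one starts with intervals whose endpoints are not atoms; in the second, the interval $A$ is closed. So we may assume in both proofs that $\mu$ is regular.

\begin{lem}\label{poisson}
For every $\beta$-ensemble, every bounded interval $J$ and every $p\ge1$,
\[
\E\,Y(J)(Y(J)-1)\le\rho(J)^2,\qquad\|Y(J)-\rho(J)\|_p\le C_p(1+\rho(J))^{1/2}.
\]
\end{lem}

\begin{proof}
Splitting $J$ at $a\in J$, we get $\E Y^a(J)\le\rho(J)$ from Lemma \ref{palm}. Integration against $\rho(da)$ over $J$ gives the first inequality. It says that the variance of $Y(J)$ is at most its mean.

Apply this to the weights $e^{s1_J}\mu$. The function $\Lambda(s)=\log\E e^{sY(J)}$ then satisfies $\Lambda''\le\Lambda'$, so that $\Lambda(s)\le(e^s-1)\rho(J)$ for all real $s$. Taking $s=\pm(1+\rho(J))^{-1/2}$ gives the second inequality.
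\end{proof}

In particular, if the variables $Y_n(J)$ are tight, then their means, and hence all their moments, are bounded. For $\beta\le2$, related correlation bounds are obtained by another method in \cite{Z}.

\begin{prop}\label{gap}
Let $A=[c-\ell,c+\ell]$. Let $f$ be locally Lipschitz, vanish at $\pm\infty$, have total variation $\tau$, and satisfy $|f'(y)|\le K(y-c)^{-2}$ outside $A$. Then, for every $\beta$-ensemble and every $p\ge1$,
\[
\|Y(f)-\E Y(f)\|_p\le C_p\Big(\tau+\tau\rho(A)+\sqrt{\tau K/\ell}\Big).
\]
\end{prop}

\begin{proof}
Put $S=\sum_{y\in Y\setminus A}f(y)$, so that $|Y(f)-S|\le\tau Y(A)$. By Lemma \ref{poisson}, $\|Y(A)\|_p\le C_p(1+\rho(A))$. It thus suffices to treat $S$, and we may assume that $\mu(\R\setminus A)>0$.

Let $\widehat Y$ be the $N$-particle ensemble with weight $1_{\R\setminus A}\mu$. Given $Y\cap A=\{a_1,\dots,a_m\}$, the configuration $Y\setminus A$ is the iterated Palm process $\widehat Y^{a_1,\dots,a_m}$. Applying Lemma \ref{palm} $m$ times, we find
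\begin{equation}\label{condmean}
|\E(S\mid Y\cap A)-\E\widehat Y(f)|\le2\tau Y(A).
\end{equation}

Now condition on $Y\cap A$ and use the variable $u=-1/(y-c)$. The remaining points form an ensemble on an interval of length $2/\ell$, on which $f$ is $K$-Lipschitz. Let $\Lambda(s)=\log\E(e^{sS}\mid Y\cap A)$. Then $\Lambda'(s)$ is the mean of $S$ after the weight is multiplied by $e^{sf}$.

Put $s_0=\beta\ell/(2K)$ and let $|s-s'|\le s_0$. By Lemma \ref{compare}, used with $g=0$ and with $g=(s'-s)f$, the mean counting functions for the parameters $s$ and $s'$ differ by at most $1$. The particle numbers agree, so $|\Lambda'(s)-\Lambda'(s')|\le\tau$. Consequently
\[
\Lambda(s)-s\Lambda'(0)\le\tau|s|+\tau s^2/(2s_0).
\]
Taking $s=\pm(\tau+\sqrt{\tau/s_0})^{-1}$ yields
\[
\|S-\E(S\mid Y\cap A)\|_p\le C_p(\tau+\sqrt{\tau K/\ell}).
\]
Together with \eqref{condmean}, this proves the proposition.
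\end{proof}

\subsection{The parameters $\gamma_1$ and $\gamma_2$}

\begin{proof}[Proof of Theorem \ref{spectral}, parts (1) and (2)]
By a diagonal approximation we may assume that the weights are regular and vanish near $0$. The points $y=-1/x$, $x\in X_n$, then form $\beta$-ensembles. The number of these points in $A=[-1,1]$ is at most $\delta$, so it is tight and has bounded mean.

Consider the continuous functions
\[
G_k=\gamma_1-\sum_\ell x_\ell\phi_k(x_\ell),\qquad H_k=\delta-\sum_\ell x_\ell^2\phi_k(x_\ell)
\]
on $\Omega$. At $\omega(X_n)$ they are the linear statistics of $x(1-\phi_k(x))$ and $x^2(1-\phi_k(x))$. As functions of $y$, these satisfy the hypotheses of Proposition \ref{gap} with $c=0$, $\ell=1$, $K\le C$ and $\tau\le Ck^{-2}$. The variances are therefore $O(k^{-2})$, uniformly in $n$.

The variance is lower semicontinuous under weak convergence, so the same bound holds under $\M$. It is summable in $k$, and hence $G_k-\E G_k\to0$ and $H_k-\E H_k\to0$ almost surely. The first relation is (2). Since $H_k\to\gamma_2$ pointwise, the second gives (1).
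\end{proof}

\section{Infinite ensembles of constant intensity}

We now assume condition (i) of Theorem \ref{main}. The sequence $Y_n$ is then tight. Pass to a subsequence that converges in law to some $Y$. By Skorokhod's theorem we may take the convergence to be almost sure. Lemma \ref{poisson} provides uniform integrability, so $Y$ has Lebesgue intensity. Lemma \ref{poisson}, and Proposition \ref{gap} for compactly supported $f$, remain true for $Y$.

\subsection{Discrepancy and the plan of the proof}
Put $\la t\ra=(1+t^2)^{1/2}$ and $\vartheta=9/20$. Define the discrepancy by $D(t)=Y(0,t]-t$ for $t\ge0$, and $D(t)=-Y(t,0]-t$ for $t<0$. As measures, $Y=dt+dD$.

\begin{lem}\label{disc}
For every $p\ge1$ we have $\|D(t)\|_p\le C_p\la t\ra^{2/5}$. Almost surely,
\begin{equation}\label{as}
\sup_{t\in\R}\,\la t\ra^{-\vartheta}|D(t)|<\infty.
\end{equation}
\end{lem}

\begin{proof}
It suffices to treat $t\ge1$. Put $r=t^{4/5}$. Let $f$ equal $1$ on $[0,t]$, vanish outside $[-r,t+r]$, and be linear on the two remaining intervals. The difference $Y(f)-Y[0,t]$ is an average of counts in pairs of intervals of length at most $r$. By Lemma \ref{poisson}, its centered $L^p$ norm is at most $C_p\sqrt r=C_pt^{2/5}$.

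For $Y(f)$, apply Proposition \ref{gap} with $c=t/2$, $\ell=t^{2/5}$, $\tau=2$ and $K\le Ct^2/r$. The resulting bound is again $C_pt^{2/5}$. Finally, \eqref{as} follows from the Borel--Cantelli lemma at integer points and the monotonicity of $t+D(t)$.
\end{proof}

For $|z|\le L$ and $R\ge2L$, integration by parts shows that
\[
W_R(z)=\lim_{R'\to\infty}\sum_{y\in Y,\ R<|y|\le R'}\log(1-z/y)
\]
exists almost surely, and that
\begin{equation}\label{tail}
\sup_{|z|\le L}|W_R(z)|\le C_L\Big(\frac{1+|D(R)|+|D(-R)|}{R}+\int_{|y|>R}\frac{|D(y)|}{y^2}dy\Big).
\end{equation}
The right side is in $L^2$, and it tends to $0$ almost surely and in $L^2$ as $R\to\infty$.

\begin{defn}
A point process $Y$ satisfying \eqref{as} is \emph{Gibbs with potential $V$} if the following holds for every bounded interval $I$. Given $Y\setminus I$ and $Y(I)=m$, the points in $I$ have Lebesgue density proportional to
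\begin{equation}\label{gibbs}
\prod_{i<j}|t_i-t_j|^\beta\prod_{i=1}^me^{-V(t_i)+\beta U(t_i)},
\end{equation}
where
\[
U(t)=\lim_{R\to\infty}\sum_{y\in Y\setminus I,\ |y|\le R}\log|1-t/y|.
\]
\end{defn}

Theorem \ref{main} will follow from three propositions, proved in the next three subsections.

\begin{prop}\label{P1}
The limit $Y$ is Gibbs with a deterministic potential $V\in L^1_{\rm loc}(\R)$.
\end{prop}

\begin{prop}\label{P2}
The law of $Y$ is translation invariant, and $V$ is constant.
\end{prop}

\begin{prop}\label{P3}
There is at most one translation invariant law of intensity one that satisfies \eqref{as}, is Gibbs with potential $0$, and obeys $\E\,Y(J)(Y(J)-1)\le|J|^2$ for all intervals $J$.
\end{prop}

\subsection{The Gibbs property}

\begin{proof}[Proof of Proposition \ref{P1}]
\emph{Step 1: the field of the distant particles.} Let $\chi_R$ be the even function that equals $1$ on $[0,R]$, vanishes on $[2R,\infty)$, and is linear in between. For $|z|<R$ put
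\[
G_{n,R}(z)=\sum_{y\in Y_n}(1-\chi_R(y))\log(1-z/y),\qquad b_{n,R}(z)=\E G_{n,R}(z).
\]
Let $L\ge1$, $R\ge4L$ and $|z|=2L$. The real and imaginary parts of the summand satisfy the hypotheses of Proposition \ref{gap} with $c=0$, $\ell=1$, $K\le C_L$ and $\tau\le C_L/R$. The means $\E Y_n[-1,1]$ are bounded, so Cauchy's formula gives
\[
\sup_n\E\sup_{|z|\le L}|G_{n,R}(z)-b_{n,R}(z)|^2=O(1/R).
\]

The function $e^{-G_{n,R}(z)}\prod_{y\in Y_n}(1-z/y)$ involves only the points in $[-2R,2R]$. For fixed $R$ it converges almost surely as $n\to\infty$. Its limit converges as $R\to\infty$ by \eqref{tail}, because $\chi_R$ is an average of sharp symmetric cutoffs. Let $R_n\to\infty$ slowly enough, and put $b_n=b_{n,R_n}$. We obtain
\begin{equation}\label{charpoly}
e^{-b_n(z)}\prod_{y\in Y_n}(1-z/y)\longrightarrow\lim_{R\to\infty}\prod_{y\in Y,\ |y|\le R}(1-z/y)
\end{equation}
locally uniformly, in probability.

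Now let $I=[-L,L]$ with $L$ an integer. Almost surely $Y$ has no point at $\pm L$. The same argument therefore gives
\begin{equation}\label{field}
U_n(t):=\sum_{y\in Y_n\setminus I}\log|1-t/y|-b_n(t)\longrightarrow U(t)
\end{equation}
uniformly on $I$, in probability.

\emph{Step 2: the effective weight.} Let $\mu_n$ be the weight of $Y_n$, and let $\kappa_n$ be the restriction of $e^{\beta b_n}\mu_n$ to $I$, normalized to have mass one. Given $Y_n\setminus I$ and $Y_n(I)=m$, the points in $I$ have law proportional to
\begin{equation}\label{cond}
\prod_{i<j}|t_i-t_j|^\beta\prod_{i=1}^me^{\beta U_n(t_i)}\kappa_n(dt_i).
\end{equation}
Passing to a further subsequence, we may assume that $\kappa_n\to\kappa$ weakly, for every integer $L$.

We claim that $\kappa$ has no atoms. Fix $a\in I$. Almost surely $a\notin Y$. So there are $m\ge1$, $K$ and $\eta>0$ for which the event
\[
Y_n(I)=m,\qquad\sup_I|U_n|<K,\qquad Y_n[a-\eta,a+\eta]=0
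\]
has probability at least some $c>0$ for all large $n$. Resample one uniformly chosen point of $Y_n\cap I$ from its conditional law given the others. This preserves the law of $Y_n$. On the above event, the new point has $\kappa_n$-density at least some $c'>0$ within distance $\eta/2$ of $a$. Hence, for $s<\eta/2$,
\[
\E Y_n(a-s,a+s)\ge cc'\kappa_n(a-s,a+s).
\]
Letting $n\to\infty$ and then $s\to0$ proves the claim.

The normalizing constant in \eqref{cond} thus has a positive limit. By \eqref{field}, the conditional laws of $Y$ are given by \eqref{cond} with $(U,\kappa)$ in place of $(U_n,\kappa_n)$. It follows that the intensity of $Y$ on $I$ has a strictly positive density with respect to $\kappa$. This intensity is Lebesgue measure, so $\kappa=e^{-V}dt$ with $V$ finite almost everywhere.

For different $L$, the measures $\kappa_n$ are normalized restrictions of the same measure. The functions $V$ therefore agree up to additive constants, and they define a function on $\R$. Further conditioning gives \eqref{gibbs} for every bounded interval.

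\emph{Step 3: integrability of $V$.} Let $I=[-L,L]$. For $x\in Y\cap I$ and $t\in I$ put
\[
q_x(t)=e^{\beta U(t)}\prod_{x'\in Y\cap I,\ x'\ne x}|t-x'|^\beta,\qquad r(x,t)=\frac{e^{-V(t)}q_x(t)}{e^{-V(x)}q_x(x)}.
\]
Given the other points, $x$ has density proportional to $e^{-V}q_x$. Therefore
\[
\E\sum_{x\in Y\cap I}\int_Ir(x,t)\,dt=|I|^2.
\]
Since $\log r\le r$, we have $V(x)-V(t)\le r(x,t)+\log(q_x(x)/q_x(t))$. Also
\[
\int_I\log^+\frac{q_x(x)}{q_x(t)}\,dt\le C_L\Big(Y[-2L,2L]+\sup_I|W_{2L}|\Big),
\]
and the right side is in $L^2$. Sum over $x\in Y\cap I$ and take expectations. This gives $\iint_{I^2}(V(x)-V(t))_+\,dx\,dt<\infty$. By symmetry and Fubini's theorem, $V\in L^1(I)$.
\end{proof}

\subsection{Removing the potential}
Fix $h\in\R$, and fix a smooth function $g:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For small $\varepsilon>0$ put
\[
\varphi(x)=h\,g(\varepsilon\log\la x\ra),\qquad S(x)=x+\varphi(x),\qquad T=S^{-1}.
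\]
In this subsection, constants may depend on $h$ but not on $\varepsilon$. The function $\varphi$ has compact support, and $|\varphi^{(j)}(x)|\le C\varepsilon\la x\ra^{-j}$ for $j=1,2,3$. Since $|Tx-x|\le|h|$, the derivatives of $Tx-x$ obey the same bounds.

\begin{lem}\label{entropy}
The relative entropy of the law of $Y$ with respect to the law of $S(Y)$ is
\[
\mathcal H=\int V\varphi'\,dx+O(\varepsilon).
\]
\end{lem}

\begin{proof}
Choose $I=[-L,L]$ containing the support of $\varphi$ in its interior. Define
\[
k(x,y)=\log\frac{Tx-Ty}{x-y},\qquad k(x,x)=\log T'(x).
\]
This kernel is smooth, and it vanishes when both arguments lie outside $I$. Let $\mathcal K_R=\sum_{x,y}k(x,y)$, where the sum is over all ordered pairs of points of $Y\cap[-R,R]$, the diagonal included. By \eqref{tail}, $\mathcal K_R$ converges almost surely and in $L^1$ to a limit $\mathcal K$.

The configurations $Y$ and $S(Y)$ agree outside $I$ and have equally many points in $I$. If $p$ is the conditional density \eqref{gibbs}, then $S(Y)$ has conditional density $p(Tt_1,\dots,Tt_m)\prod T'(t_i)$. Taking the logarithm of the ratio, and using that $Y$ has Lebesgue intensity, we get
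\begin{equation}\label{H}
\mathcal H=\int(V(Tx)-V(x))\,dx+\Big(\frac\beta2-1\Big)\int\log T'(x)\,dx-\frac\beta2\E\mathcal K.
\end{equation}
The substitution $x=S(y)$ shows that the first integral is exactly $\int V\varphi'$. It also shows that
\[
\int\log T'=-\int(1+\varphi')\log(1+\varphi')=O\Big(\int\varphi'^2\Big)=O(\varepsilon^2).
\]
It remains to prove that $\E\mathcal K=O(\varepsilon)$. Since $\E D=0$,
\begin{equation}\label{split}
\E\mathcal K_R=\iint_{[-R,R]^2}k\,dx\,dy+\E\iint_{[-R,R]^2}k\,dD(x)\,dD(y).
\end{equation}
Write $r_-$ and $r_+$ for the smaller and the larger of $\la x\ra$ and $\la y\ra$.

\emph{The first term.} After the same substitution, it equals
\[
2\int\varphi'(x)\int_{-R}^R\log|x-y|\,dy\,dx+\iint\log|x-y|\,\varphi'(x)\varphi'(y)\,dx\,dy.
\]
The first summand is $-2\int\varphi(x)\log\frac{R+x}{R-x}dx$, which tends to $0$ as $R\to\infty$. The second summand is
\[
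-\frac12\iint\Big(\frac{\varphi(x)-\varphi(y)}{x-y}\Big)^2dx\,dy.
\]
Now $|\varphi(x)-\varphi(y)|\le C\varepsilon\log(r_+/r_-)$, and this difference vanishes if $r_->e^{2/\varepsilon}$. Also $|x-y|\ge r_+-r_-$. For fixed $x$, the integral over $\{y:\la y\ra\ge\la x\ra\}$ is therefore at most $C\varepsilon^2/\la x\ra$. Integration over $\la x\ra\le e^{2/\varepsilon}$ gives $O(\varepsilon)$.

\emph{The second term.} Integrate by parts in both variables. The corner terms vanish. The other boundary terms have the form $D(\pm R)\int_I\partial_xk(x,\pm R)D(x)dx$. For fixed $\varepsilon$ we have $\partial_xk(x,\pm R)=O(1/R)$, so these terms tend to $0$ in $L^1$ by Lemma \ref{disc}. We claim that
\begin{equation}\label{kernel}
|\partial_x\partial_yk(x,y)|\le\frac{C\varepsilon\log(2r_+)}{r_-r_+^2}.
\end{equation}
Write $k=\log(1+\eta)$, where $\eta(x,y)=\int_0^1(T'-1)(sx+(1-s)y)\,ds$. If $|x-y|\le r_+/2$, then $\la\cdot\ra\ge r_+/2$ between $x$ and $y$, and differentiation gives the bound $C\varepsilon r_+^{-3}$. If $|x-y|>r_+/2$, we use
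\[
\partial_x\partial_yk=\frac1{(x-y)^2}\Big(\frac{T'(x)T'(y)}{(1+\eta)^2}-1\Big),
\]
together with $|T'-1|\le C\varepsilon/r_-$ at both points and $|\eta|\le C\varepsilon\log(2r_+)/r_+$. This proves \eqref{kernel}.

By Lemma \ref{disc}, the limit of the second term of \eqref{split} is bounded by
\[
C\varepsilon\iint r_-^{-3/5}r_+^{-8/5}\log(2r_+)\,dx\,dy\le C\varepsilon\int_1^\infty r^{-6/5}\log(2r)\,dr=O(\varepsilon).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Replacing $h$ by $-h$ changes the sign of $\int V\varphi'$. Relative entropy is nonnegative, so Lemma \ref{entropy}, applied with both signs, gives
\begin{equation}\label{small}
\int V\varphi'\,dx=O(\varepsilon),\qquad\mathcal H=O(\varepsilon).
\end{equation}
By Pinsker's inequality, the laws of $Y$ and $S(Y)$ are at total variation distance $O(\sqrt\varepsilon)$. On any fixed bounded interval, $S(Y)$ coincides with $Y+h$ when $\varepsilon$ is small. Hence $Y+h$ has the same law as $Y$.

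By \eqref{as}, moving the cutoffs $\pm R$ by a bounded amount does not change the limit that defines $U$. Thus $Y+h$ is Gibbs with potential $V(\cdot-h)$. Compare the two expressions for the conditional law in an interval $I$, for some $m\ge1$ with $\PP(Y(I)=m)>0$. They show that $V(\cdot-h)-V$ is almost everywhere constant on $I$.

This holds for all $I$ and $h$, and $V$ is locally integrable. So $V(x)=cx+c_0$ almost everywhere. Now \eqref{small} reads $c\int\varphi=O(\varepsilon)$. For $h=1$ we have $\int\varphi\to\infty$ as $\varepsilon\to0$. Therefore $c=0$.
\end{proof}

\subsection{Uniqueness}
Fix an integer $r\ge1$ and a function $F:(0,\infty)^r\to[0,1]$ such that
\[
|F(g)-F(g')|\le\sum_{j=1}^r\min\big(1,|\log(g_j/g_j')|\big).
\]
On the simplex $\Sigma_M=\{0<u_1<\dots<u_M<M\}$ put
\[
g_i=u_{i+1}-u_i,\qquad\Phi(u)=\frac1M\sum_{i=1}^{M-r}F(g_i,\dots,g_{i+r-1}).
\]

\begin{lem}\label{conc}
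Let $U$ be concave on $(0,M)$, and let $Q$ be the probability measure on $\Sigma_M$ with density proportional to $\prod_{i<j}(u_j-u_i)^\beta\prod_ie^{\beta U(u_i)}$. Let $A,B\subset\Sigma_M$ be Borel sets with $\Phi(u')-\Phi(u)\ge\varepsilon>0$ for all $u\in A$ and $u'\in B$. Then
\[
Q(A)Q(B)\le\exp\big(-\beta\varepsilon^2M/(5r^2)\big).
\]
\end{lem}

\begin{proof}
Take $u\in A$ and $u'\in B$, and put $s_i=\log(g_i/g_i')$. Then $\sum_i\min(1,|s_i|)\ge\varepsilon M/r$. By the Cauchy--Schwarz inequality, $\sum_i\min(1,s_i^2)\ge\varepsilon^2M/r^2$.

Let $q$ be the density of $Q$. Every term of $\log q$ is concave. Keeping the gain from the nearest-neighbour terms only, we obtain
\[
\log q\Big(\frac{u+u'}2\Big)-\frac{\log q(u)+\log q(u')}2\ge\beta\sum_i\log\cosh\frac{s_i}2\ge\frac{\beta\varepsilon^2M}{10r^2}.
\]
The Pr\'ekopa--Leindler inequality states that $\int f\ge(\int f_0\int f_1)^{1/2}$ whenever $f(\frac{u+u'}2)\ge(f_0(u)f_1(u'))^{1/2}$ for all $u,u'$. Apply it with $f_0=q1_A$, $f_1=q1_B$ and $f=qe^{-\beta\varepsilon^2M/(10r^2)}$.
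\end{proof}

\begin{proof}[Proof of Proposition \ref{P3}]
Let $Y$ have the stated properties, and let $x_1<x_2<\cdots$ be its positive points. For large $M$ put $\lambda=x_{M+1}/M$ and $u=(x_1,\dots,x_M)/\lambda\in\Sigma_M$. Call the remaining points of $Y$ the \emph{exterior}.

Apply the Gibbs property in $[0,L]$, condition further on the points after $x_M$, and let $L\to\infty$. We find that, given the exterior, $u$ has a law $Q$ as in Lemma \ref{conc}. The concave function $U$ is the symmetric sum of $\log|1-t/y|$ over the rescaled exterior points $y\in O:=(-\infty,0)\cup[M,\infty)$.

\emph{Step 1: typical exteriors and interiors.} Put $d(t)=\min(t,M-t)$ and $n_u(t)=\#\{i:u_i\le t\}$. For a constant $K$, call the exterior \emph{good} if
\begin{equation}\label{good}
\Big|U'(t)-\log\frac{M-t}t\Big|\le\frac{KM^\vartheta}{d(t)}\qquad(0<t<M).
\end{equation}
Let $\mathcal G$ be the set of $u\in\Sigma_M$ such that
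\[
\sup_{0<t<M}|n_u(t)-t|\le KM^\vartheta,\qquad u_1\ge M^{-2},\qquad u_M\le M-M^{-2}.
\]
We claim that for each $\eta>0$ there is $K$ such that, for all large $M$, the exterior is good and $u\in\mathcal G$ with probability at least $1-\eta$.

By \eqref{as}, with probability at least $1-\eta/2$ we have $|D(t)|\le K_0\la t\ra^\vartheta$ for all $t$, where $K_0$ is a constant. On this event, with constants depending on $K_0$, we have $|\lambda-1|\le CM^{\vartheta-1}$. The bound on $n_u(t)=\lambda t+D(\lambda t)$ follows.

The counting measure of the rescaled exterior is $\lambda\,dy+de(y)$ on $O$, where $e(y)=D(\lambda y)$ for $y<0$ and $e(y)=D(\lambda y)-D(\lambda M-)$ for $y\ge M$. Thus $|e(y)|\le C(M+|y|)^\vartheta$. Integration by parts gives
\[
U'(t)=\lambda\log\frac{M-t}t-\int_O\frac{e(y)}{(t-y)^2}\,dy.
\]
The integral is $O(M^\vartheta/d(t))$, and $|\log\frac{M-t}t|\le M/d(t)$. This proves \eqref{good}.

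Finally, when $\lambda\le2$, the last two conditions on $u$ can fail only if $Y$ has a point in $(0,2M^{-2}]$, or two points in $(0,2M]$ within distance $2M^{-2}$. Cover $(0,2M]$ by $O(M^3)$ overlapping intervals of length $4M^{-2}$ and use the bound on pairs. The probability of failure is $O(1/M)$, and the claim follows.

\emph{Step 2: comparison of two good exteriors.} Let $U,\widetilde U$ satisfy \eqref{good}, and let $Q,\widetilde Q$ be the corresponding laws. Put $G=\widetilde U-U$. For $u,u'\in\mathcal G$, the function $n_u-n_{u'}$ vanishes where $d(t)<M^{-2}$. Hence
\[
\Big|\sum_iG(u_i)-\sum_iG(u_i')\Big|=\Big|\int_0^MG'(t)\big(n_u(t)-n_{u'}(t)\big)dt\Big|\le CK^2M^{2\vartheta}\log M.
\]
Since $2\vartheta<1$, the density $d\widetilde Q/dQ$ varies on $\mathcal G$ by a factor of at most $e^{o(M)}$.

\emph{Step 3: equality of the gap distributions.} Let $a$ be the expectation, under the Palm measure of $Y$, of $F$ evaluated at the first $r$ gaps to the right of the origin. The sum of $F$ over the blocks of $r$ gaps that start in $(0,M]$ has mean $aM$. Since $Y(0,M]/M\to1$ in $L^1$ and $\lambda\to1$ almost surely, we get $\E\Phi(u)\to a$.

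Let $\widetilde Y$ be a second process with the stated properties, and define $\widetilde a$ in the same way. Suppose that $\widetilde a\ge a+3\varepsilon$ for some $\varepsilon>0$. Since $0\le\Phi\le1$, there is $c>0$ such that, for large $M$, the event $\Phi\le a+\varepsilon$ has probability at least $2c$ for $Y$, and the event $\Phi\ge\widetilde a-\varepsilon$ has probability at least $2c$ for $\widetilde Y$.

Choose $K$ by Step 1 for both processes, with $\eta=c$, and set
\[
A=\{u\in\mathcal G:\Phi(u)\le a+\varepsilon\},\qquad B=\{u\in\mathcal G:\Phi(u)\ge\widetilde a-\varepsilon\}.
\]
There are then good exteriors, for $Y$ and $\widetilde Y$ respectively, with $Q(A)\ge c$ and $\widetilde Q(B)\ge c$. By Step 2,
\[
\widetilde Q(A)\ge e^{-o(M)}\,\widetilde Q(B)\,\frac{Q(A)}{Q(B)}\ge c^2e^{-o(M)}.
\]
For large $M$ this contradicts Lemma \ref{conc}, applied to $\widetilde Q$. By symmetry, $a=\widetilde a$.

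The functions $F$ determine probability measures on $(0,\infty)^r$. So under the two Palm measures the gaps to the right of the origin have the same law. Under a Palm measure the two-sided sequence of gaps is stationary, so the Palm measures coincide. A translation invariant process of intensity one is determined by its Palm measure, and the proposition follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i). By Lemmas \ref{poisson} and \ref{disc} and Propositions \ref{P1} and \ref{P2}, every subsequential limit of $Y_n$ has the properties listed in Proposition \ref{P3}. The ensembles \eqref{cayley} also satisfy (i), so $\Sine$ has these properties too. Hence every subsequential limit is $\Sine$, which proves (ii).

Conversely, assume (ii). For each bounded interval $J$ the variables $Y_n(J)$ are tight, so all their moments are bounded by Lemma \ref{poisson}. All correlation measures therefore converge vaguely, and in particular (i) holds.

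Finally, since the whole sequence converges, Step 1 of the proof of Proposition \ref{P1} applies without passing to a subsequence. Relation \eqref{charpoly} is then the statement about characteristic polynomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{spectral}, part (3)]
As before, we may assume that the weights vanish near $0$. The configurations $\{-1/(\pi x):x\in X_n\}$ are $\beta$-ensembles. They converge in law to the configuration $\{-1/(\pi x_\ell):x_\ell\ne0\}$, because this is a continuous function of $\omega$. The limit has Lebesgue intensity by hypothesis, and the intensities converge by Lemma \ref{poisson}. Theorem \ref{main} now identifies the limit as $\Sine$.

By \eqref{as} and integration by parts, $\sum_\ell x_\ell\phi_k(x_\ell)$ converges almost surely as $k\to\infty$. By part (2), the constants $c_k$ converge as well.
\end{proof}

\end{document}
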